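\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title[Macroscopic dimension and intermediate curvature]{A note on macroscopic dimension and positive intermediate curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

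\begin{abstract}
We prove, for every $n\geq3$, that a complete $n$-manifold with finite asymptotic dimension and uniformly positive $(n-2)$-intermediate curvature has macroscopic dimension at most $n-3$. Through the covering and filling argument of He and Zhu this gives a vanishing theorem for mapping degrees. As an application we settle the Geroch problem for intermediate curvature in all dimensions: $\mathbb T^m\times\mathbb S^{n-m}$ carries positive $m$-intermediate curvature if and only if $n(m-2)>m^2-2$.
\end{abstract}

\maketitle

\section{Introduction}

The first thing one asks about a curvature condition is which closed manifolds it rules out. Positive Ricci curvature rules out $\mathbb S^1\times\mathbb S^{n-1}$ by the Bonnet-Myers theorem, and positive scalar curvature rules out $\mathbb T^n$ by the solution of the Geroch conjecture. Brendle-Hirsch-Johne \cite{BHJ24} connected these facts through the {\it $m$-intermediate curvature}
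$$\cC_m(e_1,\dots,e_m)=\sum_{i=1}^m\sum_{j=i+1}^n\sec(e_i,e_j),\qquad 1\leq m\leq n-1,$$
where $e_1,\dots,e_n$ is an orthonormal basis. Lower bounds for $\cC_m$ are understood to hold for all such bases. Thus $\cC_1$ is the Ricci curvature, $\cC_2$ is the bi-Ricci curvature and $2\cC_{n-1}$ is the scalar curvature. Their work leads to the following {\it Geroch problem for intermediate curvature}.

\begin{problem}\label{Prob: Geroch}
For which $(n,m)$ is it true that a closed oriented $n$-manifold with $\cC_m>0$ has no map of non-zero degree to $\mathbb T^m\times Y$, for any closed oriented manifold $Y^{n-m}$?
\end{problem}

The statement is true for $n\leq7$ by \cite{BHJ24}. It is false when $n(m-2)>m^2-2$, since Xu \cite{Xu25} found metrics with $\cC_m>0$ on $\mathbb T^m\times\mathbb S^{n-m}$ in this range. For $n\geq8$ this leaves $m\in\{1,2,n-2,n-1\}$, and here the minimizing hypersurfaces used in \cite{BHJ24} may be singular. The case $m=1$ is classical and the case $m=n-1$ is proved in \cite{SY22,BZ26}. For $m=2$ a Bochner argument on a single hypersurface is enough, as we shall see. The essential case is $m=n-2$.

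We treat this case as part of a problem in large-scale geometry, for which we recall two notions.

\begin{definition}
Let $M$ be a complete Riemannian manifold. It has {\it macroscopic dimension} at most $k$ if it has a locally finite open cover of multiplicity at most $k+1$ by sets of uniformly bounded diameter. It has {\it finite asymptotic dimension} if there is an integer $q$ such that, for every $r>0$, it has a cover by sets of uniformly bounded diameter in which every ball of radius $r$ meets at most $q$ members.
\end{definition}

The second notion is a quasi-isometry invariant, so it applies to finitely generated groups. It holds, for instance, for polycyclic groups, hyperbolic groups and cocompact lattices in connected Lie groups. The following version of Gromov's macroscopic dimension conjecture was studied by Xu \cite{Xu25}.

\begin{question}\label{Ques: width}
Does a complete $n$-manifold with $\cC_m\geq1$ have macroscopic dimension at most $m-1$?
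\end{question}

For $m=2$, Xu answered this affirmatively for simply connected manifolds with $n\leq5$ and gave counterexamples for $n\geq6$. For $m=n-1$ an affirmative answer has recently been given by OpenAI \cite{OAI26b,OAI26c}. Warped products like those of \cite{Xu25,CH26} give a negative answer whenever $(n-m)(m-1)\geq2m$ (see Appendix \ref{Append}). So the only family left undecided with $m\geq3$ is again $m=n-2$. For it the scalar curvature theorem gives the bound $n-2$, while the expected bound is $n-3$.

On the topological side, Mazurowski-Wang-Yao \cite{MWY25} conjectured that $\cC_m>0$ is impossible on a closed $n$-manifold whose universal cover has no homology in degrees above $n-m$. They proved this for $n\leq5$, and for most $m$ when $n=6$.

We now state the main result.

\begin{theorem}\label{Thm: main}
For all $n\geq3$ and $q\geq1$ there is $r=r(n,q)$ with the following property. Let $(M^n,g)$ be complete with $\cC_{n-2}\geq1$. Suppose that $M$ is covered by sets of diameter at most $D$, and that every ball of radius $r$ meets at most $q$ of them. Then $M$ has a locally finite open cover of multiplicity at most $n-2$ by sets of diameter at most $D+r$.

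In particular, if $M$ has finite asymptotic dimension, then its macroscopic dimension is at most $n-3$.
\end{theorem}

The bound $n-3$ is attained by $\mathbb S^3\times\R^{n-3}$. For closed manifolds we obtain a vanishing theorem.

\begin{corollary}\label{Cor: vanishing}
Let $M$ and $X$ be closed connected oriented $n$-manifolds, $n\geq3$. Suppose that $\pi_1(X)$ has finite asymptotic dimension and that the universal cover satisfies $H_k(\tilde X,\mathbb Z)=0$ for all $k\geq3$. If $M$ carries a metric with $\cC_{n-2}>0$, then every continuous map $M\to X$ has degree zero.
\end{corollary}

Taking $M=X$ gives the case $m=n-2$ of the conjecture of Mazurowski-Wang-Yao for these fundamental groups, in every dimension. One may also take $X=B^{n-2}\times\mathbb S^2$, with $B$ aspherical and $\pi_1(B)$ of finite asymptotic dimension. The choice $B=\mathbb T^{n-2}$ leads to a complete solution of Problem \ref{Prob: Geroch}.

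\begin{theorem}\label{Thm: Geroch}
Let $n\geq3$ and $1\leq m\leq n-1$. The statement in Problem \ref{Prob: Geroch} is true if and only if $n(m-2)\leq m^2-2$.
\end{theorem}

\begin{remark}
Theorem \ref{Thm: Geroch} has no additional hypothesis. We have not been able to remove the assumption on the asymptotic dimension from Theorem \ref{Thm: main} and Corollary \ref{Cor: vanishing}. So Question \ref{Ques: width} and the conjecture of \cite{MWY25} are settled here, for $m=n-2$, only under that assumption.
\end{remark}

Our deduction of Corollary \ref{Cor: vanishing} from Theorem \ref{Thm: main} follows the argument by which He and Zhu \cite{HZ23}, building on \cite{Gro20,CL24}, proved their rational homology vanishing theorem. One pulls back a covering so that the lifted map is proper, cuts with $\mu$-bubbles, and fills the resulting pieces within a bounded distance in the covering of the target. They cut once and then use a filling radius bound. We need a whole system of cuts, no $n-2$ of which meet. To produce it we open each $\mu$-bubble into a long cylinder, and along this cylinder we carry out a deformation supplied by induction on the dimension.

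The idea of stretching a metric by graphs comes from \cite{OAI26a}, and graphs that degenerate to cylinders appear in Schoen-Yau's study of Jang's equation \cite{SY81}. The use of covering estimates and superharmonic functions near a singular set is inspired by \cite{BW26,BZ26}. We use no result of \cite{OAI26a,OAI26b,OAI26c}. We know only the statements of the last two papers, so there may be further overlap in method.

\section{The proof}

Until the proof of Theorem \ref{Thm: main}, manifolds have no boundary but may be incomplete or disconnected. Define the continuous function
$$V_g=R_g-2\max\{0,\max\sec_g\},$$
where the inner maximum is over the planes at a given point. Then $V_{g+dt^2}=V_g$, and $V_g\leq0$ on surfaces. We have $2\cC_{n-2}=R_g-2\sec(e_{n-1},e_n)$, and if this is always positive then some sectional curvature is positive. Hence $\cC_{n-2}\geq1$ implies $V_g\geq2$.

For a measurable function $w$ which is locally bounded below, we write $g\succeq w$ if
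$$\int4|d\varphi|^2+V_g\varphi^2\geq\int w\varphi^2\qquad\mbox{for all }\varphi\in C_c^\infty,$$
with norms and volume taken with respect to $g$. For a smooth function $f$ put
$$V_{g,f}=V_g-2\Delta f-|df|^2,\qquad \Delta_f=\Delta+\langle\nabla f,\nabla\cdot\rangle.$$
Integration by parts gives, for $\varphi=e^{f/2}\xi\in C_c^\infty$ and smooth $v>0$,
\begin{equation}\label{Eq: weight}
\int4|d\varphi|^2+V_g\varphi^2=\int\big(4|d\xi|^2+V_{g,f}\xi^2\big)e^f,
\end{equation}
\begin{equation}\label{Eq: Barta}
\int|d\xi|^2e^f\geq-\int\frac{\Delta_fv}{v}\,\xi^2e^f.
\end{equation}

If $g\succeq w$ with $w$ continuous, and $e$ is a positive continuous function, then $V_{g,f}\geq w-e$ for some $f$. Indeed, choose a smooth function $Q$ with $V_g-w\leq Q\leq V_g-w+e$. The operator $-4\Delta+Q$ is nonnegative, so it has a positive smooth supersolution $e^{f/2}$ (see \cite{FS80} for noncompact components).

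Our first lemma allows us to patch such inequalities together.

\begin{lemma}\label{Lem: glue}
Let $\zeta:N\to[0,1]$ be smooth. If $g\succeq w$ holds on each of the open sets $\{\zeta>0\}$ and $\{\zeta<1\}$, then $g\succeq w-10|d\zeta|^2$ on $N$.
\end{lemma}

\begin{proof}
By approximation we may use $\varphi\sin(\pi\zeta/2)$ and $\varphi\cos(\pi\zeta/2)$ as test functions on the two sets. Add the two inequalities and use $\pi^2<10$.
\end{proof}

We turn to graphs. Fix $(N,g)$ and $f$. For a function $v$, the metric $g_v=g+dv^2$ is the metric of its graph in $N\times\R$. Put
$$\Theta=(1+|dv|_g^2)^{-1/2},\qquad H_v=-e^{-f}\diver_g(e^f\Theta\nabla v),\qquad \mathcal P[v]=V_{g_v,f}-2\frac{\Delta^v_f\Theta}{\Theta},$$
where $\Delta_f^v$ is the weighted Laplacian of $g_v$. Let $\nu$ be the upward unit normal of the graph and $\II=\nabla\nu$, so that $H_v=\tr\II+\nu(f)$.

\begin{lemma}\label{Lem: graph}
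With $B=|\II|^2+\Ric(\nu,\nu)-\nabla^2f(\nu,\nu)$, computed in $N\times\R$, we have
\begin{align}
-\Delta_f^v\Theta&=B\Theta-\Theta^2\langle dH_v,dv\rangle_g,\label{Eq: Jacobi}\\
\mathcal P[v]&\geq V_{g,f}+H_v^2-2\Theta\langle dH_v,dv\rangle_g.\label{Eq: graph}
\end{align}
\end{lemma}

\begin{proof}
The linearization of the weighted mean curvature is $-\Delta_f^v-B$. Vertical translation preserves the weighted mean curvature. Its normal speed is $\Theta$, and its tangential part is the $g_v$-gradient of $v$. This gives \eqref{Eq: Jacobi}.

The Gauss equation and the formula for the Laplacian on a hypersurface give
$$R_{g_v}-2\Delta_{g_v}f-|df|^2_{g_v}=R_g-2\Delta_gf-|df|^2_g-2B+|\II|^2+H_v^2.$$
For a plane $\sigma$ tangent to the graph we also have
$$2\sec_{g_v}(\sigma)=2\sec_{g+dt^2}(\sigma)+2\det(\II|_\sigma)\leq2\max\{0,\max\sec_g\}+|\II|^2.$$
Hence $V_{g_v,f}\geq V_{g,f}-2B+H_v^2$, and \eqref{Eq: graph} follows from \eqref{Eq: Jacobi}.
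\end{proof}

By a {\it $\mu$-bubble} in an $n$-manifold we mean the compact, possibly empty, boundary $\Sigma$ of a set $E$ which minimizes $\int_{\partial^*E}e^f-\int_Ehe^f$, where $f$ and $h$ are smooth. We use the standard theory of such minimizers \cite{Sim83,Mag12}. The singular set $Z\subset\Sigma$ is compact, is empty if $n\leq7$, and has Hausdorff dimension at most $n-8$ otherwise. If the data converge smoothly, then minimizers subconverge to a minimizer. Their boundaries converge locally in the Hausdorff sense, and smoothly with multiplicity one near the regular points of the limit. We write $\Sigma^\circ=\Sigma\setminus Z$.

The next lemma opens a $\mu$-bubble into a long cylinder by a compactly supported deformation.

\begin{lemma}\label{Lem: wall}
Let $(N^n,g)$, $n\geq3$, satisfy $g\succeq w$ with $w$ continuous. Let $\lambda>0$ and $\theta:N\to[-1,1]$ be smooth, with $|d\theta|\leq\lambda/8$ and with $\theta+1$ compactly supported in an open set $U$. Let $K$ be a compact subset of the interior of $\{\theta=1\}$, and put
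$$w'=w-\lambda^2-2|d\log\lambda|_g^2.$$
Then there are a smooth function $f$ and, for all large $T$, a smooth path of functions $u_{T,s}$, $s\in[0,1]$, from $0$ to a function $u_T$, all supported in a fixed compact subset of $U$, with the following properties.
\begin{itemize}
\item[(a)] With respect to each metric $g'=g+du_{T,s}^2$,
$$\int\big(2|d\xi|^2+V_{g',f}\xi^2\big)e^f\geq\int w'\xi^2e^f\qquad\mbox{for all }\xi\in C_c^\infty(N).$$
In particular $g'\succeq w'$.
\item[(b)] We have $u_T\geq T$ on $K$, and $|H_{u_T}|$ is bounded independently of $T$.
\item[(c)] There are a $\mu$-bubble $\Sigma\subset U$, a sequence $T\to\infty$ and numbers $t_T\in[T/3,2T/3]$ such that the graphs of $u_T-t_T$ converge to $\Sigma\times\R$. The convergence is local Hausdorff convergence, and it is smooth with multiplicity one near $\Sigma^\circ\times\R$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $f$ with $V_{g,f}\geq w-\lambda^2/4$. Choose $\chi\in C_c^\infty(U,[0,1])$ equal to $1$ near $\supp(\theta+1)$. Embed a neighborhood of $\supp\chi$ isometrically in a closed $n$-manifold $\hat N$. Extend $f$ and $\lambda>0$ smoothly, and extend $\theta$ by $-1$. Let $Y\subset\hat N$ be the closure of $\{\chi\neq1\}$, and let $Y'$ be a compact neighborhood of $Y$ disjoint from $\supp(\theta+1)$. In this proof, constants $C$ do not depend on $T$ or $s$.

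{\it Step 1. The equation.} For a number $a\in(0,\pi/2)$, fixed in Step 2, put $h_s=\lambda\tan\big(a(s\theta+s-1)\big)$. Then, near $\supp\chi$,
\begin{equation}\label{Eq: h}
2|dh_s|\leq2|h_s|\,|d\log\lambda|+\tfrac12(\lambda^2+h_s^2)\leq h_s^2+\tfrac12\lambda^2+2|d\log\lambda|^2.
\end{equation}
Choose a smooth function $\beta=\beta_T$ on $\R$ with $\beta'>0$ such that $\beta(t)=Tt$ for $t\leq0$, $\beta$ is affine on $[1,T-1]$, $\beta(T)\leq1/T$, and $\beta'\geq T$ on $[T,\infty)$. On $\hat N$ consider
\begin{equation}\label{Eq: PDE}
H_v=h_s-\beta(v).
\end{equation}

The maximum principle gives $\min h_s\leq\beta(v)\leq\max h_s$. So $v$ is bounded for each $T$, and $|H_v|\leq C$. From \eqref{Eq: Jacobi} we get
\begin{equation}\label{Eq: Theta}
-\Delta_f^v\Theta\geq-C\Theta+\beta'(v)(1-\Theta^2).
\end{equation}
Evaluating this at a minimum of $\Theta$ bounds $|dv|$ for each $T$, and elliptic regularity \cite{GT01} then bounds the higher derivatives. The linearized operator is invertible because $\beta'>0$. The continuity method, starting from $h=0$ and $v=0$, now gives a unique smooth solution $v=v_{T,s}$, which depends smoothly on $s$.

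By \eqref{Eq: graph},
$$\mathcal P[v]\geq V_{g,f}+(h_s-\beta(v))^2-2\Theta|dh_s||dv|+2\beta'(v)\Theta|dv|^2.$$
Where $\beta'(v)\geq T$, the last two terms add up to at least $-C/T$. Elsewhere $|\beta(v)|\leq1/T$, and we use $\Theta|dv|\leq1$ and \eqref{Eq: h}. In both cases
\begin{equation}\label{Eq: P}
\mathcal P[v]\geq w'\quad\mbox{on }\supp\chi\mbox{ for large }T.
\end{equation}

{\it Step 2. Barriers.} Fix $r>0$, smaller than the injectivity radius of $\hat N$, such that $\theta=-1$ on the $r$-neighborhood of $Y'$ and $\theta=1$ on the $r$-neighborhood of $K$. The hemispheres $b=\pm\sqrt{r^2-\dist(x,\cdot)^2}$ satisfy $|H_b|\leq C_r$. Fix $a$ so that $\lambda\tan a>C_r+1$ on $\hat N$.

Let $x\in Y'$ and let $b$ be the lower hemisphere centered at $x$. It has infinite slope at its boundary, so $v-b$ has an interior maximum $y$. There $H_v\geq-C_r$, whence $\beta(v(y))<0$. It follows that $v(x)\leq v(y)+b(x)-b(y)<0$. Upper hemispheres give the corresponding lower bound on $K$. Thus
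\begin{equation}\label{Eq: barrier}
v_{T,s}<0\mbox{ on }Y',\qquad v_{T,1}>T\mbox{ on }K.
\end{equation}

{\it Step 3. Cutting off.} On $Y'$ we have $\beta(v)=Tv$, so $T|v|\leq C$. Take a smooth function $\zeta\geq0$ which vanishes near $Y$ and equals $1$ outside $Y'$. At a minimum of $\Theta+\zeta$, either the value is at least $1$, or the point lies in $Y'$. In the second case \eqref{Eq: Theta} gives $T(1-\Theta^2)\leq C$ there, since $|\Delta_f^v\zeta|\leq C$. Therefore $T|dv|^2\leq C$ near $Y$.

So, with respect to the metric $Tg$, the function $Tv$ is bounded in $C^1$ near $Y$, and \eqref{Eq: PDE} is a uniformly elliptic equation for it. Hence all its derivatives are bounded. As $T\to\infty$, every pointed limit based in $Y$ is a bounded solution of $-\Delta\bar v+\bar v=\mathrm{const}$ on $\R^n$, and is therefore constant. This shows that
$$T^{1-j/2}|\nabla^jv|\to0\quad\mbox{on }Y\qquad(j=1,2,3),$$
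uniformly in $s$. The same holds for $\chi v$. Now $\mathcal P[u]-V_{g,f}$ tends to zero when $|\nabla u|$, $|\nabla^2u|$ and $|\nabla u||\nabla^3u|$ do. Together with \eqref{Eq: P}, this gives $\mathcal P[\chi v]\geq w'$ on all of $N$ for large $T$.

For $s=0$ we have $h_0<0$, so $v_{T,0}<0$ everywhere and the preceding estimates hold on all of $\hat N$. Thus also $\mathcal P[s'\chi v_{T,0}]\geq w'$ for $s'\in[0,1]$. Let $u_{T,s}$ run first through the functions $s'\chi v_{T,0}$ and then through the functions $\chi v_{T,s}$. Here and below, concatenated paths are reparametrized so as to be smooth. Then (a) follows from \eqref{Eq: Barta} and \eqref{Eq: weight}, and we have also proved (b).

{\it Step 4. The limit.} Let $v=v_{T,1}$. Extend $e^f\nu$ to $\hat N\times\R$ independently of $t$. Its divergence is $e^f(h_1-\beta(v))$. Since $\beta$ is increasing, the divergence theorem shows that the subgraph of $v$ minimizes
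$$\int_{\partial^*E}e^f-\int_E(h_1-\beta(t))e^f$$
under compact perturbations.

As $\hat N$ has finite volume, we can choose $t_T\in[T/3,2T/3]$ such that the volume of $\{|v-t_T|\leq\sqrt T\}$ tends to zero. The functions $\beta(\cdot+t_T)$ tend to zero smoothly on compact sets. So the subgraphs of $v-t_T$ subconverge to a minimizer for $h_1$. By the choice of $t_T$ it has the form $E\times\R$, and so $\Sigma=\partial E$ is a $\mu$-bubble. By \eqref{Eq: barrier}, $\Sigma$ is disjoint from $Y$, and $u_T=v$ wherever one of the two is positive. This proves (c).
\end{proof}

To deal with singularities we need a strongly superharmonic function with poles on $Z$.

\begin{lemma}\label{Lem: potential}
Let $Z\neq\emptyset$ be the singular set of a $\mu$-bubble in $N^n$, and let $\rho=\dist(\cdot,Z)$. There are constants $c,C>0$ and a smooth function $\psi_0\geq0$ on $N\setminus Z$, vanishing outside a compact subset of $N$, such that
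$$c\rho^{-2}\leq\psi_0\leq C\rho^{-2}\quad\mbox{and}\quad|d\psi_0|\leq C\rho^{-3}\qquad\mbox{near }Z,$$
and such that $\tr_\Pi\nabla^2\psi_0\leq C-c\psi_0^2$ for every $n$-plane $\Pi$ tangent to $(N\setminus Z)\times\R$.
\end{lemma}

\begin{proof}
Here $n\geq8$. We claim that there is $\delta>0$ such that, for $z\in Z$ and $R\leq\delta$, the set $Z\cap\bar B_R(z)$ is covered by finitely many balls centered in $Z$ whose radii satisfy
$$\delta R\leq R_i\leq R/2,\qquad\sum R_i^{n-7}\leq R^{n-7}.$$
Otherwise we rescale a sequence of counterexamples, with $\delta\to0$, to $R=1$. A subsequence converges to a perimeter minimizer in $\R^n$, whose singular set is $\mathcal H^{n-7}$-null. Cover its part in the closed unit ball by finitely many open balls with radii $\rho_i\leq1/6$ and $\sum(3\rho_i)^{n-7}\leq1$. By smooth convergence at regular points, these balls eventually cover the rescaled singular sets in the unit ball. Tripling the radii and moving the centers into $Z$ gives a contradiction.

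Apply the claim repeatedly, until all radii lie in $[\delta r,r)$. Together with the compactness of $Z$, this shows that
\begin{equation}\label{Eq: count}
\#(S\cap B_R(x))\leq C(R/r)^{n-7}
\end{equation}
for every $r$-separated set $S\subset Z$, every $x$, and every $R\geq r$.

For $j\geq1$ let $r_j=2^{-j}$, and let $\{x_{ij}\}_i$ be a maximal $r_j$-separated subset of $Z$. Put $d_{ij}=\dist(\cdot,x_{ij})$ and $D_{ij}=(d_{ij}^2+r_j^2)^{1/2}$. Fix $r_*$ so small that on the $2r_*$-balls about points of $Z$ the squared distance $d^2$ from the center is smooth and satisfies $\nabla^2(d^2/2)\geq(1-\frac1{2n})g$. Let $\kappa\geq0$ be a cutoff function equal to $1$ on $[0,r_*/2]$ and to $0$ on $[r_*,\infty)$. Define
$$\psi_0=\sum_{j}\sum_ir_j^{n-6}\,\kappa(d_{ij})\,D_{ij}^{4-n}.$$

By \eqref{Eq: count}, $\sum_{i,j}r_j^{n-6}\leq C\sum_jr_j<\infty$, so $\psi_0$ is smooth off $Z$. Summing over dyadic shells and using \eqref{Eq: count} again, we find
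$$\psi_0\leq C\sum_j\frac{r_j}{(\rho+r_j)^3}\leq C\rho^{-2},\qquad|d\psi_0|\leq C\sum_j\frac{r_j}{(\rho+r_j)^4}\leq C\rho^{-3}.$$
The trace of $g$ over $\Pi$ is at least $n-1$. So, where $d_{ij}\leq r_*$,
$$\tr_\Pi\nabla^2D_{ij}^{4-n}\leq-(n-4)D_{ij}^{2-n}\Big(n-\frac32-(n-2)\Big)=-\frac{n-4}2D_{ij}^{2-n}.$$
The terms with $d_{ij}\geq r_*/2$ contribute a bounded amount to $\nabla^2\psi_0$. Near $Z$ there is a term for which both $r_j$ and $D_{ij}$ are comparable to $\rho$. It gives $\psi_0\geq c\rho^{-2}$ and $\tr_\Pi\nabla^2\psi_0\leq C-c\rho^{-4}$.
\end{proof}

We come to the main step. It says that, after a deformation of the metric, a slowly varying map to $\R^k$ with $k\geq n-2$ can be moved off the origin and still vary slowly. Slowness is measured against a variable length scale $\ell$. On $\R^k$ we use the maximum norm, and we write $|dG|=\max_i|dG_i|$.

\begin{proposition}\label{Prop: push}
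Let $n\geq3$ and $k\geq n-2$, or let $(n,k)=(2,0)$. For each $L\geq1$ there is $C_*=C_*(n,k,L)$ with the following property. On $(N^n,g)$ let $\ell>0$ and $G:N\to\R^k$ be smooth, and let $w\geq0$ be continuous. Suppose that $\{|G|\leq1\}$ is compact and that, for some $A\geq C_*$,
$$g\succeq w+A\ell^{-2},\qquad|d\ell|\leq L,\qquad\ell|dG|\leq L.$$
Then there are a smooth path $(g_s,\ell_s)$, $s\in[0,1]$, of metrics and positive functions starting at $(g,\ell)$, and a smooth map $G':N\to\R^k$, such that
\begin{itemize}
\item[(i)] $(g_s,\ell_s,G')=(g,\ell,G)$ outside a fixed compact subset of $\{|G|<1\}$;
\item[(ii)] $g_s\succeq w+C_*^{-1}A\ell_s^{-2}$, $\ g\leq C_*g_s$, $\ \ell_s\leq C_*\ell\ $ and $\ |d\ell_s|_{g_s}\leq C_*$;
\item[(iii)] $\ell_1|dG'|_{g_1}\leq C_*$ and $|G'|\geq1/C_*$ everywhere.
\end{itemize}
\end{proposition}

\begin{proof}
If $(n,k)=(2,0)$, then $N$ is a closed surface and $V_g\leq0$. The test function $\varphi=1$ shows that $N$ is empty, and there is nothing to prove.

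Let $n\geq3$, and assume the proposition for the pair $(n-1,n-3)$. Below, $C$ denotes constants that depend only on $n,k,L$, and $A$ is taken large in terms of them. All other constants, including those in $O(\cdot)$, may depend on the data and on earlier choices. Put
$$J=(G_2,\dots,G_{n-2}):N\to\R^{n-3}.$$

{\it Step 1. Inserting a cylinder.} Choose a smooth function $\vartheta:\R^k\to[-1,1]$ which equals $1$ near $\{|y|\leq1/2\}$ and $-1$ outside a compact subset of $\{|y|<1\}$. Apply Lemma \ref{Lem: wall} with
$$\theta=\vartheta\circ G,\qquad\lambda=C/\ell,\qquad U=\{|G|<1\},\qquad K=\{|G|\leq1/2\}.$$
The loss $\lambda^2+2|d\log\lambda|^2$ is at most $C\ell^{-2}$. We obtain metrics $g^T=g+du_T^2$ and a $\mu$-bubble $\Sigma$ with singular set $Z$. Let $\gamma$ be the induced metric on $\Sigma^\circ$. From now on $T$ runs through the sequence in (c).

Take $\psi_0$ from Lemma \ref{Lem: potential}, with $\psi_0=0$ if $Z=\emptyset$. The graphs have bounded mean curvature, so
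$$\Delta_f^{u_T}\psi_0\leq c_1-4c_0\psi_0^2$$
with $c_0,c_1>0$ independent of $T$. Fix $\varepsilon>0$ such that $\varepsilon(c_1+1)\leq\ell^{-2}$ on $\Sigma\cup\supp\psi_0$, and put
$$\psi=1+\varepsilon\psi_0,\qquad P=\varepsilon c_0\psi_0^2/\psi.$$
We set $\psi=\infty$ on $Z$. Near $Z$ the functions $\psi$ and $P$ are comparable to $\rho^{-2}$, and $|d\log\psi|=O(\rho^{-1})$. Off $Z$ we have
$$-2\frac{\Delta_f^{u_T}\sqrt\psi}{\sqrt\psi}=-\frac{\Delta_f^{u_T}\psi}{\psi}+\frac12|d\log\psi|_{g^T}^2\geq4P-\ell^{-2}+\frac12|d\log\psi|^2_{g^T}.$$

Part (a) of Lemma \ref{Lem: wall} uses only half of the term $4|d\xi|^2$ in \eqref{Eq: weight}. We estimate the other half by \eqref{Eq: Barta}, applied to the weak supersolutions $\min\{\sqrt\psi,j\}$, and let $j\to\infty$. The result is
\begin{equation}\label{Eq: gT}
g^T\succeq w+(A-C)\ell^{-2}+4P+\tfrac12|d\log\psi|^2_{g^T}\qquad\mbox{on }N.
\end{equation}
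By smooth convergence the same inequality holds on $\Sigma^\circ\times\R$. Testing it with products in which the factor on $\R$ varies more and more slowly, we get
\begin{equation}\label{Eq: gamma}
\gamma\succeq w+(A-C)\ell^{-2}+4P+\tfrac12|d\log\psi|^2_{\gamma}\qquad\mbox{on }\Sigma^\circ.
\end{equation}

{\it Step 2. Restoring compactness.} The set $\Sigma^\circ\cap\{|J|\leq1/4\}$ need not be compact, so we first modify $(\gamma,\ell,J)$ to a triple $(\tilde\gamma,\tilde\ell,\tilde J)$. If $Z=\emptyset$ we change nothing.

Suppose $Z\neq\emptyset$. The compact set $J(Z)\subset\R^{n-3}$ has measure zero, so it misses a small cube inside $\{|y|<1/4\}$. By expanding this cube we get a diffeomorphism $\Phi$ of $\R^{n-3}$, compactly supported in $\{|y|<1/2\}$, such that $\hat J=\Phi\circ J$ satisfies $|\hat J|>1/4$ on $Z$. Choose $\eta\in(0,1)$ with $\eta\ell|d\hat J|\leq L$ on $N$. Then choose $\Lambda>1$ so large that
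\begin{equation}\label{Eq: Lambda}
P\geq A(\eta\ell)^{-2}\qquad\mbox{on }\{\psi\geq\Lambda\}\setminus Z.
\end{equation}

We apply Lemma \ref{Lem: wall} a second time, now on $(\Sigma^\circ,\gamma)$. Take $\lambda_0=\sqrt{\delta\psi}$, with $\delta>0$ so small that $\lambda_0^2\leq P+\varepsilon$. Since $|d\log\psi|=O(\lambda_0)$, there is a function $\theta_0$ of $\log\psi$ with $|d\theta_0|\leq\lambda_0/8$ which equals $1$ on $\{\psi\leq2\Lambda\}$ and $-1$ near $Z$. The loss is
$$\lambda_0^2+2|d\log\lambda_0|_\gamma^2\leq P+\ell^{-2}+\tfrac12|d\log\psi|_\gamma^2.$$
So by \eqref{Eq: gamma}, for every large $T_0$ we get a compactly supported path of metrics $\gamma'\geq\gamma$, from $\gamma$ to $\tilde\gamma=\gamma+du^2$, along which
\begin{equation}\label{Eq: neck}
\gamma'\succeq w+\tfrac12A\ell^{-2}+3P.
\end{equation}
Here $u\geq T_0$ on $\{\psi\leq\Lambda\}$, $u=0$ near $Z$, and $|du|_{\tilde\gamma}\leq1$.

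Fix a smooth function $b:\R\to[0,1]$ with $b=0$ on $(-\infty,0]$ and $b=1$ on $[1,\infty)$. Define
$$\tilde J=\hat J+b(2u/T_0)(J-\hat J),\qquad\tilde\ell=\big(\eta+(1-\eta)\,b(2u/T_0-1)\big)\ell.$$
Where $u\geq T_0/2$ we have $\tilde J=J$, and where $u\leq T_0/2$ we have $\tilde\ell=\eta\ell$. Hence we can fix $T_0$ so that
$$|d\tilde\ell|_{\tilde\gamma}\leq L+1,\qquad\tilde\ell\,|d\tilde J|_{\tilde\gamma}\leq L+1.$$
By \eqref{Eq: Lambda} and \eqref{Eq: neck},
$$\tilde\gamma\succeq w+2P+\tfrac12A(\ell')^{-2}\qquad\mbox{whenever }\tilde\ell\leq\ell'\leq\ell.$$
Finally, $\tilde J=\hat J$ near $Z$, so $\{|\tilde J|\leq1/4\}$ is a compact subset of $\Sigma^\circ\cap\{|J|<1/2\}$.

{\it Step 3. Using the induction hypothesis.} Apply the proposition to $(\Sigma^\circ,\tilde\gamma,\tilde\ell,4\tilde J)$, with $w+2P$ in place of $w$ and $A/2$ in place of $A$. Denote the resulting map by $4J^\sharp$. Starting from $(\gamma,\ell,J)$, we perform four deformations in turn:
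\begin{itemize}
\item change $\gamma$ to $\tilde\gamma$ along the path of Step 2;
\item change $\ell$ linearly to $\tilde\ell$;
\item follow the path of metrics and scales given by the induction hypothesis;
\item change $J$ linearly to $J^\sharp$.
\end{itemize}
This gives a smooth path $(\gamma_s,l_s,J_s)$, $s\in[0,1]$, on $\Sigma^\circ$ such that
\begin{equation}\label{Eq: path}
\begin{gathered}
\gamma_s\succeq w+2P+C^{-1}Al_s^{-2},\qquad\gamma\leq C\gamma_s,\qquad l_s\leq C\ell,\\
|dl_s|_{\gamma_s}+l_s|dJ_s|_{\gamma_s}\leq C,\qquad|J_1|\geq1/C.
\end{gathered}
\end{equation}
Put $k_s=\gamma_s-\gamma$. Near $Z$ the path has the form
\begin{equation}\label{Eq: near Z}
k_s=0,\qquad l_s=a_1(s)\ell,\qquad J_s=J+a_2(s)(\hat J-J),
\end{equation}
where $a_1\in[\eta,1]$, $a_2\in[0,1]$, and $a_1=\eta$ whenever $a_2>0$.

The expressions in \eqref{Eq: near Z} are smooth on $N$, and the path differs from them only on a compact subset of $\Sigma^\circ$. We can therefore extend $k_s,l_s,J_s$ to smooth families on $N$, starting at $0,\ell,J$, such that $J_s=J$ on $\{|J|\geq1/2\}$ and \eqref{Eq: near Z} holds on $\{\psi\geq\Lambda_1\}$ for some $\Lambda_1\geq\Lambda$. If $Z=\emptyset$ we take $\Lambda_1=2$, so that this set is empty.

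{\it Step 4. Placing the path along the cylinder.} Let $\sigma:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. We shall choose a large number $S$, and afterwards a large $T$. Put $\tau=(u_T-t_T)/S$, so that $|d\tau|_{g^T}\leq1/S$. On $N$ define
\begin{gather*}
g_s=g^T+k_{s\sigma(\tau)},\qquad\ell_s=l_{s\sigma(\tau)},\\
G'=\big(G_1+2b(\tau),\,J_{\sigma(\tau)},\,G_{n-1},\dots,G_k\big).
\end{gather*}
The required path consists of the path of Step 1 from $g$ to $g^T$, with $\ell$ fixed, followed by $(g_s,\ell_s)$. The first part satisfies (i) and (ii) by Lemma \ref{Lem: wall}. Since $\tau\leq-T/(3S)$ off the support of $u_T$, condition (i) holds throughout.

On $\{|\tau|\geq2\}\cup\{\psi\geq\Lambda_1\}$ we have $g_s=g^T\geq g$. There the pointwise bounds in (ii) and the derivative bound in (iii) follow from the hypotheses and \eqref{Eq: near Z}, because differentiating $\tau$ only adds terms $O(1/S)$.

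The rest of $N$ lies in $\{|\tau|\leq2,\ \psi\leq\Lambda_1\}$. As $T\to\infty$, this set lies in a region of the graph which converges smoothly to a precompact part of $\Sigma^\circ\times\R$. On it the triple $(g_s,\ell_s,J_{\sigma(\tau)})$ converges smoothly, uniformly in $s$, to
$$\big(\gamma_{s\sigma(t/S)}+dt^2,\ l_{s\sigma(t/S)},\ J_{\sigma(t/S)}\big).$$
So the same bounds follow there from \eqref{Eq: path}. In particular $g_s$ is a metric and $\ell_s>0$.

Next we prove the first inequality in (ii). The curvature tensor of $\gamma_{s\sigma(t/S)}+dt^2$ differs by $O(1/S)$ from that of the product over each slice. By \eqref{Eq: path} and Fubini's theorem,
\begin{equation}\label{Eq: cylinder}
\gamma_{s\sigma(t/S)}+dt^2\succeq w+2P+C^{-1}A\,l_{s\sigma(t/S)}^{-2}-O(1/S).
\end{equation}
Since $|d\log\psi|^2=O(P)$ on $\{\psi\geq\Lambda_1\}$, there is a function $\zeta_0$ of $\log\psi$, with values in $[0,1]$, which equals $1$ on $\{\psi\leq\Lambda_1\}$, vanishes near $Z$, and satisfies $20|d\zeta_0|_g^2\leq P$. It does not depend on $S$ or $T$. Put $\zeta=\sigma(\tau/2)\zeta_0$. We claim that
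\begin{equation}\label{Eq: pieces}
g_s\succeq w+P+C^{-1}A\ell_s^{-2}
\end{equation}
on each of $\{\zeta>0\}$ and $\{\zeta<1\}$.

The first set stays a fixed distance from $Z$ and lies in $\{|\tau|<4\}$. So \eqref{Eq: pieces} follows there from \eqref{Eq: cylinder} and smooth convergence on a fixed compact subset of $\Sigma^\circ\times\R$, after enlarging $C$. On the second set $g_s=g^T$, and at each of its points either $\ell_s=\ell$, or else $\psi\geq\Lambda$ and $\ell_s\geq\eta\ell$. So \eqref{Eq: pieces} follows from \eqref{Eq: gT} and \eqref{Eq: Lambda}. Moreover $10|d\zeta|_{g_s}^2\leq P+O(S^{-2})$, and $d\zeta$ is supported in a fixed compact set. Lemma \ref{Lem: glue} now gives (ii).

It remains to bound $|G'|$ from below. There are three cases.
\begin{itemize}
\item If $\tau\geq1$, then $|G|<1$ and $b(\tau)=1$. So the first coordinate of $G'$ is at least $1$.
\item If $\tau\leq-1$, then $u_T<T$, so some coordinate satisfies $|G_i|>1/2$. This coordinate is the same in $G'$, because $b(\tau)=0$ and $J_s=J$ on $\{|J|\geq1/2\}$.
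\item If $|\tau|\leq1$, then $J_{\sigma(\tau)}=J_1$. For large $T$ these points lie in an arbitrarily small neighborhood of $\Sigma$, and $|J_1|\geq1/C$ on $\Sigma$.
\end{itemize}
This proves (iii) and completes the induction.
\end{proof}

With Proposition \ref{Prop: push} at hand, we can push a map off the faces of a cube, one dimension at a time.

\begin{proof}[Proof of Theorem \ref{Thm: main}]
Let $\{U_\alpha\}_{\alpha\in I}$ be the given cover, and let $U_\alpha^+$ be the open $(r/2)$-neighborhood of $U_\alpha$. The sets $U_\alpha^+$ are precompact and form a locally finite family. A {\it configuration of type $(j,A,L)$} consists of a metric $g'$ on $M$, a smooth function $\ell>0$, and smooth functions $F_\alpha:M\to[0,1]$ such that
\begin{itemize}
\item $F_\alpha=1$ on $U_\alpha$ and $F_\alpha=0$ outside $U_\alpha^+$;
\item at each point at most $j$ of the values $F_\alpha$ lie in $(0,1)$;
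\item $g'\succeq A\ell^{-2}$, $\ |d\ell|_{g'}\leq L\ $ and $\ \ell|dF_\alpha|_{g'}\leq L$.
\end{itemize}
Since $V_g\geq2$, we obtain a configuration of type $(q,2r^2,4)$ from $g'=g$, $\ell=r$ and smoothed distance cutoffs.

We claim that for $j\geq n-2$ there is $C=C(n,j,L)$ such that a configuration of type $(j,A,L)$ with $A\geq C$ yields one of type $(j-1,A/C-C,C)$.

Consider $F=(F_\alpha):M\to[0,1]^I$. An open $j$-face $e$ of this cube is given by a set $I_e$ of $j$ free coordinates and by values $0$ or $1$ for the other coordinates. The sets $N_e=F^{-1}(e)$ are disjoint and locally finite. They are open, because near a point of $N_e$ no further coordinate can take a value in $(0,1)$. The map
$$G^e=(4F_\alpha-2)_{\alpha\in I_e}:N_e\to(-2,2)^j$$
is proper. Apply Proposition \ref{Prop: push} to each $(N_e,g',\ell,G^e)$ with $w=0$. The changes are compactly supported in the sets $\{|G^e|<1\}$, so the final metrics and scales fit together to a pair $(g'',\ell'')$ on $M$.

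Let $\zeta$ vanish outside $\bigcup N_e$. On $N_e$ let it be a fixed bump function of $G^e$, equal to $1$ where $|G^e|\leq1$ and to $0$ where $|G^e|\geq3/2$. Nothing has changed on $\{\zeta<1\}$, so Lemma \ref{Lem: glue} gives
$$g''\succeq(A/C-C)(\ell'')^{-2}.$$

On $N_e$ replace $F_\alpha$, for $\alpha\in I_e$, by $\frac12+\frac14(G^e)'_\alpha$. The resulting functions are smooth on $M$. Compose all of them with a fixed smooth function $\R\to[0,1]$ which equals $0$ up to $\frac12-\frac1{4C_*}$ and $1$ from $\frac12+\frac1{4C_*}$ on. The values $0$ and $1$ are preserved. By (iii), at each point of $N_e$ one of the $j$ free coordinates has become $0$ or $1$. The derivative bounds follow from (ii) and (iii). This proves the claim.

The constants do not depend on $r$. So if $r=r(n,q)$ is large enough, at most $q$ applications of the claim produce a configuration with $j\leq n-3$. Its map $F$ takes values in the $(n-3)$-skeleton of the cube, and locally in a finite subcomplex. Pull back the open stars of the vertices of the barycentric subdivision of this skeleton. We get a locally finite open cover of $M$ of multiplicity at most $n-2$.

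On the star of the origin all coordinates are at most $1/2$. Its preimage is empty, because the $U_\alpha$ cover $M$. On every other open star some fixed coordinate $\alpha$ is positive, so its preimage lies in $U_\alpha^+$. This set has diameter at most $D+r$.
\end{proof}

The corollary follows by lifting and filling, as in \cite{HZ23}.

\begin{proof}[Proof of Corollary \ref{Cor: vanishing}]
Suppose that $\Psi:M\to X$ has non-zero degree. We may assume that $\Psi$ is smooth and that $\cC_{n-2}\geq1$. The image of $\pi_1(M)$ has finite index, so after replacing $X$ by a finite cover we may assume that $\Psi$ is surjective on fundamental groups.

Let $\bar M\to M$ be the pull-back of $\tilde X\to X$. The lift $\bar\Psi:\bar M\to\tilde X$ is proper and Lipschitz, and has non-zero degree. The complete manifold $\bar M$ is quasi-isometric to $\pi_1(X)$. By Theorem \ref{Thm: main} it has a locally finite open cover $\{O_a\}$ of multiplicity at most $n-2$ by sets of uniformly bounded diameter.

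In $\tilde X$, every cycle of dimension $k\geq3$ and diameter at most $d$ bounds a chain within a distance depending only on $k$ and $d$. Indeed, a deck transformation moves the cycle into a fixed compact smooth domain. The $k$-th homology of this domain is finitely generated and dies in $\tilde X$, so it dies in a larger compact domain.

Let $c$ be the fundamental cycle of a triangulation of $\bar M$ in which each simplex lies in some $O_a$. By exactness of the Mayer-Vietoris resolution there are finite $(n-p)$-chains $c_{a_0\dots a_p}$, alternating in the indices and supported in $O_{a_0}\cap\dots\cap O_{a_p}$, such that
$$c=\sum_ac_a,\qquad\partial c_{a_0\dots a_p}=\sum_bc_{ba_0\dots a_p}.$$
They vanish for $p\geq n-2$.

By descending induction on $p$ we construct $(n-p+1)$-chains $e_{a_0\dots a_p}$ in $\tilde X$, alternating in the indices and lying within a uniformly bounded distance of $\bar\Psi(O_{a_0})$, such that
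\begin{equation}\label{Eq: fill}
\partial e_{a_0\dots a_p}=\bar\Psi_\#c_{a_0\dots a_p}-\sum_be_{ba_0\dots a_p}.
\end{equation}
We take $e_{a_0\dots a_p}=0$ when $O_{a_0}\cap\dots\cap O_{a_p}=\emptyset$, and so in particular for $p\geq n-2$. Let $p\leq n-3$. By the induction hypothesis, the boundary of the right-hand side of \eqref{Eq: fill} is $\sum_{b,b'}e_{b'ba_0\dots a_p}$, which vanishes by antisymmetry. So the right-hand side is a cycle of dimension $n-p\geq3$ and of uniformly bounded diameter, and we fill it as above.

Now sum \eqref{Eq: fill} over all $a_0$ for $p=0$. The sums are locally finite because $\bar\Psi$ is proper, and $\sum_{a,b}e_{ba}=0$. Hence $\bar\Psi_\#c$ is a locally finite boundary. This contradicts $\deg\bar\Psi\neq0$.
\end{proof}

It remains to solve the Geroch problem.

\begin{proof}[Proof of Theorem \ref{Thm: Geroch}]
By \cite{Xu25} and \cite{BHJ24}, we only need to prove the statement when $n\geq8$ and $n(m-2)\leq m^2-2$. This inequality is equivalent to $(m-2)(n-m-2)\leq2$, which forces $m\in\{1,2,n-2,n-1\}$. The case $m=1$ follows from the Bonnet-Myers theorem. The case $m=n-1$ is the theorem of \cite{SY22,BZ26} that a closed oriented manifold with a map of non-zero degree to $\mathbb T^n$ has no metric of positive scalar curvature. In the two remaining cases suppose that $M\to\mathbb T^m\times Y$ has non-zero degree and that $\cC_m>0$ on $M$.

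{\it Case 1. $m=n-2$.} Compose with a degree one map $Y\to\mathbb S^2$. This contradicts Corollary \ref{Cor: vanishing} for $X=\mathbb T^{n-2}\times\mathbb S^2$.

{\it Case 2. $m=2$.} We adapt the Bochner argument for stable minimal hypersurfaces (compare \cite{Tan96}). Let $\cC_2\geq\kappa>0$. There are closed integral $1$-forms $\alpha',\alpha$ and a closed $(n-2)$-form $\Omega$ with $\int_M\alpha'\wedge\alpha\wedge\Omega\neq0$. Let $\Sigma$ be an area-minimizing integral cycle Poincar\'e dual to $\alpha'$. Then $\int_\Sigma\alpha\wedge\Omega\neq0$, where integrals are counted with multiplicity. The regular part $\Sigma^\circ$ is two-sided and stable, the singular set $Z$ is compact with $\mathcal H^{n-5}(Z)=0$, and balls of radius $r$ have mass $O(r^{n-1})$.

By minimality $\diver_\Sigma(\alpha|_\Sigma)$ is bounded. For $\varepsilon>0$ solve $\diver_\Sigma(\alpha+dv)=\varepsilon v$ with zero boundary values on an exhaustion of $\Sigma^\circ$. By the maximum principle we obtain in the limit a bounded solution $v$ on $\Sigma^\circ$. Put $\omega=\alpha|_\Sigma+dv$. Since $Z$ has zero capacity, the Caccioppoli inequality gives $\int_{B_r}|\omega|^2\leq C_\varepsilon r^{n-3}$. Covering $Z$ by balls with $\sum r_i^{n-5}\to0$, we obtain cutoff functions $\chi_j\to1$, compactly supported in $\Sigma^\circ$, with
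$$\int(1+|\omega|^2)|d\chi_j|^2\to0.$$

The Bochner formula and the Gauss equation give
\begin{gather*}
\tfrac12\Delta|\omega|^2=|\nabla\omega|^2+\Ric_\Sigma(\omega,\omega)+\varepsilon\langle\omega-\alpha,\omega\rangle,\\
\Ric_\Sigma(\omega,\omega)+\big(|\II|^2+\Ric(\nu,\nu)\big)|\omega|^2\geq\kappa|\omega|^2.
\end{gather*}
Insert $\chi_j|\omega|$ in the stability inequality and let $j\to\infty$. We obtain
$$\kappa\int_\Sigma|\omega|^2\leq\varepsilon\int_\Sigma\langle\alpha-\omega,\omega\rangle\leq\frac\varepsilon4\int_\Sigma|\alpha|^2.$$
The same cutoffs show that $\int_\Sigma dv\wedge\Omega=0$. Hence $\int_\Sigma\alpha\wedge\Omega=\int_\Sigma\omega\wedge\Omega\to0$ as $\varepsilon\to0$, a contradiction.
\end{proof}

\appendix
\section{Examples for the other values of $m$}\label{Append}

\begin{theorem}
If $(n-m)(m-1)\geq2m$, then $\R^m\times\mathbb S^{n-m}$ has a complete metric with $\cC_m\geq1$, finite asymptotic dimension, and macroscopic dimension at least $m$.
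\end{theorem}

The metrics are of the kind constructed in \cite{Xu25} (see also \cite{CH26}). We include the computation to show that, for $m\geq3$, Theorem \ref{Thm: main} has no analogue with $m\leq n-3$.

\begin{proof}
Put $p=m-1$ and $d=n-m$. The hypothesis $dp\geq2m$ implies $p\geq1$ and $d\geq3$. On $\R\times\R^p\times\mathbb S^d$ consider the complete metric
$$g=dr^2+e^{r^2}dx^2+\varepsilon^2v^2g_{\mathbb S^d},\qquad v=e^{-pr^2/4}.$$
Its curvature operator is diagonal in an adapted frame. The planes tangent to $\mathbb S^d$ have curvature $\varepsilon^{-2}e^{pr^2/2}-p^2r^2/4$. The other eigenvalues are $O(1+r^2)$ and do not depend on $\varepsilon$. So for small $\varepsilon$ the planes tangent to $\mathbb S^d$ have the largest sectional curvature, and $\cC_m$ is smallest on frames spanning the base $B=(\R^m,dr^2+e^{r^2}dx^2)$. For these frames
$$2\cC_m=R_B-2d\,\frac{\Delta_Bv}{v}=(d-2)p+p\Big(\frac{dp}2-m\Big)r^2\geq1.$$
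After scaling we have $\cC_m\geq1$.

On $\R^m\times\{\mathrm{pt}\}$ the distance of $g$ is at least the Euclidean distance. Lebesgue's covering lemma then shows that the macroscopic dimension is at least $m$.

Finally, given $R>0$, consider the slabs $\{kR\leq r<(k+1)R\}$. Let $\mu_k$ be the minimum of $e^{r^2/2}$ on the $R$-neighborhood of the $k$-th slab. Divide that slab according to a grid of cubes of side $R/\mu_k$ in $\R^p$. The pieces have uniformly bounded diameter, and a ball of radius $R/2$ meets at most $3^m$ of them. So the asymptotic dimension is finite.
\end{proof}

\end{document}
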